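\documentclass[10pt]{scrarticle}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{bbm}
\usepackage{enumitem}
\usepackage[top=3cm,bottom=3cm,left=2.4cm,right=2.4cm]{geometry}
\usepackage{hyperref}
\hypersetup{urlcolor=blue,linkcolor=cyan,citecolor=cyan,colorlinks=true}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem*{Conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gal}{\operatorname{Gal}}
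\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rH}{\operatorname{H}}
\newcommand{\rT}{\operatorname{T}}
\newcommand{\rV}{\operatorname{V}}
\newcommand{\intg}{\mathrm{int}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Sha}{\mathrm{I\!I\!I}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\uM}{\underline{M}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\numberwithin{equation}{section}

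\title{On the Bloch--Kato Conjecture for $A$-Motivic Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\textbf{Abstract}\end{center}
Bloch and Kato conjectured that the $\ell$-adic regulator identifies the integral part of the motivic cohomology of a motive over a number field with a Selmer group. For Anderson $A$-motives, Gazda defined the integral part by means of maximal models and proved one inclusion: integral extensions are unramified at the finite places which do not divide $\ell$.

We prove the counterpart of the full statement on the regulator. We introduce period rings which supply the missing local conditions, above $\ell$ and above $\infty$, and we show that the $\ell$-adic regulator is an isomorphism onto the module they cut out. This holds for every $\ell$ and every $A$-motive, whatever its reduction and weights and whether or not it is uniformizable, and it has an exact integral form. Over a local field and in negative weights, the integral part is even isomorphic to the product of its Galois counterparts.

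We end with regulated extensions. Their Selmer spaces have a finite dimension which does not depend on $\ell$, and their Tate--Shafarevich module is finite.

{\footnotesize\tableofcontents}

\section{Introduction}
\subsection{The number field picture}
Let $F$ be a number field, let $M$ be an object of the conjectural category $\cM\cM_F$ of mixed motives over $F$, and let $\ell$ be a prime. An extension of $\one$ by $M$ has a class in $\rH^1(F,V_\ell M)$, and one would like to know which classes arise in this way. Bloch and Kato \cite{BK} proposed an answer in terms of local conditions. At each finite place $\fp$ they defined subspaces
\[
\rH^1_f(F_\fp,V_\ell M)\subset \rH^1_g(F_\fp,V_\ell M)\subset \rH^1(F_\fp,V_\ell M).
\]
If $\fp\nmid\ell$, the first consists of the unramified classes and the second is the whole space. If $\fp\mid\ell$, they consist of the classes which split over Fontaine's rings $B_{\mathrm{cris}}$ and $B_{\mathrm{dR}}$ respectively. A global class lies in $\rH^1_f(F,V_\ell M)$ if it satisfies the first condition everywhere. It lies in $\rH^1_g(F,V_\ell M)$ if it satisfies the second everywhere and the first almost everywhere. The following statements are open in general (see \cite[\S 5]{BK}, \cite{FPR}, \cite{scholl}).

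\begin{Conjecture*}
For every prime $\ell$:
\begin{enumerate}[label=(BK$\arabic*$),leftmargin=*]
\item\label{BK1} an extension is $\fp$-integral if and only if its class lies in $\rH^1_f(F_\fp,V_\ell M)$, whether or not $\fp$ divides $\ell$;
\item\label{BK2} $\Ext^1_{\cM\cM_F}(\one,M)\otimes\bQ_\ell\cong \rH^1_g(F,V_\ell M)$ and $\Ext^1_{\cO_F}(\one,M)\otimes\bQ_\ell\cong \rH^1_f(F,V_\ell M)$;
\item\label{BK3} the $\ell$-part of the Tate--Shafarevich group of $M$ is finite, and it vanishes for almost all $\ell$.
\end{enumerate}
\end{Conjecture*}

\subsection{The function field picture}
We formulate and prove the counterparts of these three statements for Anderson $A$-motives. The part of the Bloch--Kato conjectures which concerns $L$-values is not addressed here.

\subsubsection*{The setting}
Let $C$ be a smooth, projective and geometrically irreducible curve over a finite field $\bF$ of cardinality $q$. Let $K$ be its function field, $\infty$ a closed point, and $A$ the ring of functions regular outside $\infty$. Unlabeled tensor products are over $\bF$. For a field $E$ containing $K$, let $\tau$ be the $A$-linear $q$-Frobenius of $A\otimes E$, and let $\fj$ be the kernel of the multiplication $A\otimes E\to E$. An \emph{$A$-motive} $\uM$ over $E$ is a finite projective $A\otimes E$-module $M$ with an isomorphism $\tau_M:(\tau^*M)[\fj^{-1}]\to M[\fj^{-1}]$ (\cite{anderson}, \cite{gazda}). These form an exact category $\cM_E$.

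Let $\ell$ be a maximal ideal of $A$, with completions $A_\ell\subset K_\ell$. The $\ell$-adic realization $\rT_\ell\uM$ is an $A_\ell$-linear Galois representation, and we put $\rV_\ell\uM:=\rT_\ell\uM\otimes_AK$. It gives rise to the \emph{$\ell$-adic regulator}
\[
r_\ell:\Ext^1_{\cM_E}(\one,\uM)\longrightarrow \rH^1(E,\rT_\ell\uM).
\]

Let $F_\fp$ be a finite extension of $K_\fm$, for a maximal ideal $\fm$ of $A$, and let $\cO_\fp$ be its valuation ring. Building on Gardeyn's work \cite{gardeyn}, Gazda \cite{gazda} attached to an $A$-motive over $F_\fp$ a \emph{maximal model} $M_{\cO_\fp}$, and used it to define the module $\Ext^1_{\cO_\fp}(\one,\uM)$ of \emph{integral extensions}. His main theorem \cite[Thm.~D]{gazda} says that
\begin{equation}\label{eq:gazda}
r_\ell\left(\Ext^1_{\cO_\fp}(\one,\uM)\right)\ \text{consists of unramified classes, provided that }\ell\neq\fm.
\end{equation}
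This is one implication of \ref{BK1}, away from the residual characteristic.

\subsubsection*{The local conditions}
Let $E$ be a finite extension of any completion of $K$, with uniformizer $\varpi$, and let $\cO^s$ be the valuation ring of a separable closure of $E$. We use the period rings
\[
\bA_f:=(A\otimes\cO^s)^\wedge_\ell[\omega^{-1}],\qquad \bA_g:=\bA_f[\varpi^{-1}],
\]
where $\omega$ is the $\ell$-adic Carlitz period if $E$ lies above $\ell$, and $\omega=1$ otherwise. For a representation $T$, we let $\rH^1_f(E,T)$ and $\rH^1_g(E,T)$ consist of the classes which split over $\bA_f$ and $\bA_g$. For $T=\rT_\ell\uM$, these conditions have a familiar meaning in three cases.
\begin{enumerate}[label=$-$]
\item At a finite place not above $\ell$, $\rH^1_f$ consists of the unramified classes (Proposition \ref{prop:unramified}).
\item At any place not above $\ell$, $\rH^1_g$ consists of the classes of finite conductor (Proposition \ref{prop:conductor}).
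\item At a place above $\ell$ where $\uM$ has good reduction, $\rH^1_f\otimes_AK$ consists of the extensions which are crystalline in the sense of Hartl--Kim \cite{HK} (Proposition \ref{prop:crystalline}).
\end{enumerate}
It matters that $\cO^s$ is not completed. With a completed algebraic closure, which is the direct transposition of Fontaine's construction, the condition can become empty (Remark \ref{rmk:completed}).

\subsubsection*{The integral part over a local field}
At a finite place, the definition of models can be imitated for Galois representations (Definition \ref{def:model}). This yields a third submodule $\rH^1_\intg(F_\fp,T)$, which again only depends on $T$. Our first result removes the restriction on $\ell$ in \eqref{eq:gazda}, and it determines both the span of the image and the inverse image (Theorems \ref{thm:model} and \ref{thm:local}, Corollary \ref{cor:criterion}).

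\begin{MainTheorem}\label{mthm:local}
Let $\uM$ be an $A$-motive over $F_\fp$, let $\ell$ be any maximal ideal of $A$, and let $T=\rT_\ell\uM$.
\begin{enumerate}[label=$(\arabic*)$]
\item The $\ell$-adic completion of $M_{\cO_\fp}$ is the largest model of $T$.
\item We have $\rH^1_\intg(F_\fp,T)\subset\rH^1_f(F_\fp,T)$. The quotient is torsion, and it is zero if $\ell\neq\fm$.
\item The images of $\Ext^1_{\cO_\fp}(\one,\uM)$ and $\Ext^1_{\cM_{F_\fp}}(\one,\uM)$ span $\rH^1_\intg(F_\fp,T)$ and $\rH^1_g(F_\fp,T)$ over $A_\ell$, and
\[
r_\ell:\frac{\Ext^1_{\cM_{F_\fp}}(\one,\uM)}{\Ext^1_{\cO_\fp}(\one,\uM)}\otimes_AA_\ell\stackrel{\sim}{\longrightarrow}\frac{\rH^1_g(F_\fp,T)}{\rH^1_\intg(F_\fp,T)}.
\]
\end{enumerate}
In particular, an extension is integral if and only if its class lies in $\rH^1_\intg$ for all $\ell$. For any one $\ell$, it has a nonzero multiple which is integral if and only if its class lies in $\rH^1_f(F_\fp,\rV_\ell\uM)$.
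\end{MainTheorem}

Here and below, a nonzero multiple means a multiple by a nonzero scalar. The last sentence is the counterpart of \ref{BK1}. In negative weights no extension of scalars is needed, and the integral part is itself a module of Galois cohomology (Theorem \ref{thm:negative}).

\begin{MainTheorem}\label{mthm:negative}
Let $\uM$ be an $A$-motive over $F_\fp$ whose weights are all negative. Then
\[
(r_\ell)_\ell:\Ext^1_{\cO_\fp}(\one,\uM)\stackrel{\sim}{\longrightarrow}\prod_\ell\rH^1_\intg(F_\fp,\rT_\ell\uM),
\]
and the product of the factors with $\ell\neq\fm$ is finite. Hence $\Ext^1_{\cO_\fp}(\one,\uM)\otimes_AK\cong\rH^1_f(F_\fp,\rV_\fm\uM)$.
\end{MainTheorem}

Thus, in negative weights, the primes allowed in \eqref{eq:gazda} only see a finite quotient of the integral part. The rest is seen at $\ell=\fm$.

\subsubsection*{The integral part over a global field}
Let $F$ be a finite extension of $K$, possibly inseparable, and let $\cO_F$ be the integral closure of $A$ in $F$. Let $\rH^1_g(F,T)$ consist of the classes which are unramified almost everywhere and which lie in $\rH^1_g$ at every place, the infinite ones included. Inside it, let $\rH^1_\intg(\cO_F,T)$ consist of the classes which lie in $\rH^1_\intg$ at every finite place. The space $\rH^1_f(\cO_F,V)$ is defined likewise with $\rH^1_f$. Our main result is the counterpart of \ref{BK2} (see Theorem \ref{thm:global}, which also covers rings of $S$-integers).

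\begin{MainTheorem}\label{mthm:global}
For every $A$-motive $\uM$ over $F$ and every maximal ideal $\ell$ of $A$, the regulator induces isomorphisms
\begin{align*}
\Ext^1_{\cM_F}(\one,\uM)\otimes_AA_\ell&\stackrel{\sim}{\longrightarrow}\rH^1_g(F,\rT_\ell\uM),\\
\Ext^1_{\cO_F}(\one,\uM)\otimes_AA_\ell&\stackrel{\sim}{\longrightarrow}\rH^1_\intg(\cO_F,\rT_\ell\uM),\\
\Ext^1_{\cO_F}(\one,\uM)\otimes_AK_\ell&\stackrel{\sim}{\longrightarrow}\rH^1_f(\cO_F,\rV_\ell\uM).
\end{align*}
\end{MainTheorem}

\subsubsection*{Selmer modules of regulated extensions}
The modules of Theorem \ref{mthm:global} have infinite rank in general. To get finiteness one proceeds as in \cite{gazda2}, and keeps the integral extensions which are regulated and which split analytically at the infinite places. We denote this module by $\Ext^{1,\reg}_{\cO_F,\infty}(\one,\uM)$. The matching local conditions define a Selmer space $\Sel(\rV_\ell\uM)$ and a Tate--Shafarevich module $\Sha(\uM)$ (Definition \ref{def:selmer}). We obtain the counterpart of \ref{BK3} (Theorem \ref{thm:selmer}).

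\begin{MainTheorem}\label{mthm:selmer}
Let $\uM$ be an $A$-motive over $F$. Then $\Ext^{1,\reg}_{\cO_F,\infty}(\one,\uM)\otimes_AK_\ell\cong\Sel(\rV_\ell\uM)$ for all $\ell$, and the dimension of this space is finite and independent of $\ell$. The module $\Sha(\uM)$ is finite. If the weights of $\uM$ are all negative, then
\[
\dim_{K_\ell}\Sel(\rV_\ell\uM)=[F:K]\cdot\dim_F\frac{M+\tau_M(\tau^*M)}{M}-\sum_{v\mid\infty}\dim_{K_\ell}\rH^0(F_v,\rV_\ell\uM).
\]
\end{MainTheorem}

\subsubsection*{Related work}
The analogue of Theorem \ref{mthm:global} in degree zero is the Tate conjecture for $A$-motives, proved by Taguchi \cite{taguchi} and Tamagawa \cite{tamagawa}. The injectivity in Theorem \ref{mthm:global} is close to that theorem and to Stalder's semisimplicity theorem \cite{stalder}. What is new, to our knowledge, is the description of the image.

Fontaine's theory in equal characteristic is due to Genestier--Lafforgue \cite{GL} and Hartl \cite{hartl}, and the period $\omega$ comes from it. V.~Lafforgue \cite{lafforgue} used this theory to express special $L$-values through extension groups of shtukas. For the Carlitz module, Taelman \cite{taelman2} related units and class modules to flat cohomology. The finite generation of the motivic module in Theorem \ref{mthm:selmer} and the formula for its rank are due to Taelman \cite{taelman} for Drinfeld modules, and to Gazda \cite{gazda2} for rigid analytically trivial $A$-motives. We adapt their method to the general case. Other borrowed ideas are credited where they are used.

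\subsection{Plan of the paper}
Section \ref{sec:periods} lists the results we take from \cite{gazda}, introduces the period rings, computes their Galois invariants and defines the local conditions. Section \ref{sec:local} deals with $A$-motives over a local field, and contains the proofs of Theorems \ref{mthm:local} and \ref{mthm:negative}. In Section \ref{sec:global} we glue the local statements by an adelic argument and obtain Theorem \ref{mthm:global}. Section \ref{sec:selmer} is devoted to Theorem \ref{mthm:selmer}.

\section{Period rings and local conditions}\label{sec:periods}
We fix a maximal ideal $\ell$ of $A$, with residue field $\bF_\ell$, and a uniformizer $z\in A$ at $\ell$. For an $\bF$-algebra $R$ we put
\[
\cA(R):=\varprojlim_n\,(A/\ell^n)\otimes R=(\bF_\ell\otimes R)[\![z]\!].
\]
The $q$-Frobenius of $R$ induces an $A_\ell$-linear endomorphism $\tau$ of $\cA(R)$. If $R$ is Noetherian, $\cA(R)$ is Noetherian and flat over $A\otimes R$.

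\subsection{Recollection on $A$-motives}\label{subsec:recollection}
Let $E$ be a field containing $K$, and write $\kappa:A\to E$ for the inclusion. Let $E^s\subset\bar E$ be a separable and an algebraic closure, and $G_E=\Gal(E^s|E)$. By a \emph{representation} we mean a finite free $A_\ell$-module $T$ with a continuous action of $G_E$. We let $\tau$ act on $T\otimes_{A_\ell}\cA(E^s)$ through the second factor, and we put
\[
D(T):=\left(T\otimes_{A_\ell}\cA(E^s)\right)^{G_E}.
\]
Given $m\in D(T)$, the equation $\xi-\tau\xi=m$ has a solution in $T\otimes_{A_\ell}\cA(E^s)$, unique up to $T$. We denote by $\delta(m)\in\rH^1(E,T)$ the class of the continuous cocycle $\sigma\mapsto\xi-\sigma\xi$. The kernel of $\delta$ is $(\id-\tau)D(T)$.

Let $\uM$ be an $A$-motive over $E$. We abbreviate $\tau_M(\tau^*x)$ to $\tau_Mx$, and we put
\[
\hat M:=M\otimes_{A\otimes E}\cA(E),\qquad M':=M+\tau_M(\tau^*M)\subset M[\fj^{-1}]\subset\hat M.
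\]
We use the following results of \cite{gazda}.
\begin{enumerate}[label=(G$\arabic*$),leftmargin=*]
\item\label{G1} (Thm.~A, Cor.~5.5.) There is a natural isomorphism $\iota:M[\fj^{-1}]/(\id-\tau_M)M\to\Ext^1_{\cM_E}(\one,\uM)$. The regulated extensions form the submodule $\Ext^{1,\reg}_{\cM_E}(\one,\uM)=\iota(M')$.
\item\label{G2} (\S 2.3.) The module $T=\rT_\ell\uM$ of $\tau_M$-fixed points of $M\otimes_{A\otimes E}\cA(E^s)$ is a representation, and $T\otimes_{A_\ell}\cA(E^s)=M\otimes_{A\otimes E}\cA(E^s)$. Thus $(D(T),\tau)=(\hat M,\tau_M)$. The map $\delta:\hat M\to\rH^1(E,T)$ is surjective, and $r_\ell\circ\iota=\delta$.
\item\label{G3} (Thms.~C and E, \S 4.4.) Let $(R,E)$ be $(\cO_\fp,F_\fp)$ or $(\cO_F,F)$. A \emph{model} of $\uM$ is a finitely generated $A\otimes R$-submodule $L$ of $M$ which spans $M$ over $E$ and satisfies $\tau_ML\subset L[\fj^{-1}]$. There is a model $M_R$ which contains all the others. It is projective over $A\otimes R$, and $M_{\cO_F}\otimes_{\cO_F}\cO_\fp=M_{\cO_\fp}$. The map $\iota$ induces an isomorphism $M_R[\fj^{-1}]/(\id-\tau_M)M_R\to\Ext^1_R(\one,\uM)$. An extension over $F$ is integral if and only if it is integral at every $\fp$.
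\item\label{G4} (\S 3.1.) The isocrystal of $\uM$ at $\infty$ has a filtration with pure subquotients. The \emph{weights} of $\uM$ are the opposites of their slopes.
\end{enumerate}

We sometimes restrict the coefficients. Let $t\in A$ be nonconstant and let $\theta=\kappa(t)$. Then $A$ is finite free over $\bF[t]$, the module $M$ is finite free over $E[t]$, and $t-\theta\in\fj$. In a basis of $M$ over $E[t]$ we have $\tau_Mx=\Phi\,\tau(x)$ for a matrix $\Phi$ over $E[t,(t-\theta)^{-1}]$. We put
\[
\Phi_n:=\Phi\,\tau(\Phi)\cdots\tau^{n-1}(\Phi).
\]
As the class group of $A$ is finite, one may choose for $t$ a generator of a power of $\ell$. In that case $\cA(R)=A\otimes_{\bF[t]}R[\![t]\!]$. We write $\deg$ for the largest degree in $t$ of the entries of a matrix over $E(\!(t^{-1})\!)$.

\begin{Lemma}\label{lem:weights}
If the weights of $\uM$ are all negative, then $\deg\Phi_n$ tends to $-\infty$.
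\end{Lemma}
\begin{proof}
The isocrystal of $\uM$ at $\infty$ is $M\otimes_{E[t]}E(\!(t^{-1})\!)$, and the assertion does not depend on the choice of a basis of this space. It holds for a pure isocrystal of positive slope, since a power of the Frobenius then maps some $E[\![t^{-1}]\!]$-lattice $\Lambda$ into $t^{-1}\Lambda$. It passes to extensions: if $\Phi=\left(\begin{smallmatrix}\Phi'&B\\0&\Phi''\end{smallmatrix}\right)$, the upper right block of $\Phi_n$ is $\sum_{a+b=n-1}\Phi'_a\tau^a(B)\tau^{a+1}(\Phi''_b)$. We conclude by \ref{G4}.
\end{proof}

\subsection{The rings $\bA_f$ and $\bA_g$}
Until the end of Section \ref{sec:local}, $E=k(\!(\varpi)\!)$ is a finite extension of the completion of $K$ at some place, and we say that $E$ \emph{lies above} this place. Let $\cO\subset\cO^s\subset\bar\cO$ be the valuation rings of $E\subset E^s\subset\bar E$, and normalize the valuation by $v_E(\varpi)=1$. The ring of \emph{bounded} elements of $\cA(E)$ is
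\[
\cA^b=\cA^b(E):=\cA(\cO)[\varpi^{-1}].
\]
The ring $\cA(\cO)$ is a finite product of local rings, and $\cA^b$ is a finite product of principal ideal domains. Finite projective modules of constant rank over either ring are therefore free.

The ring $\cA(\bar E)$ is a product of copies of $\bar E[\![z]\!]$, indexed by the $\bF$-embeddings of $\bF_\ell$ in $\bar E$. The automorphism $\tau$ permutes the components cyclically and raises the coefficients to the $q$th power. We let $\|x\|\in[0,+\infty]$ be the supremum of the absolute values of all the coefficients of $x$, and likewise for vectors and matrices. We have the estimate
\begin{equation}\label{eq:estimate}
\tau(y)=\Psi y+b\quad\Longrightarrow\quad\|y\|\leq\max\left(\|\Psi\|^{1/(q-1)},\|b\|^{1/q}\right).
\end{equation}
Indeed, the norm $\nu$ of the truncation of $y$ modulo $z^n$ is finite and satisfies $\nu^q\leq\max(\|\Psi\|\nu,\|b\|)$.

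\medskip
Suppose that $E$ lies above $\ell$, and put $\zeta:=\kappa(z)$, so that $0<|\zeta|<1$. Then $\kappa$ extends to $A_\ell\to\cO$, and $\cA(\cO)$ is a product of copies of $\cO[\![z]\!]$. The ideal $\fj\cA(\cO)$ is the kernel of the multiplication $\cA(\cO)\to\cO$. It is therefore generated by
\[
j:=(z-\zeta,1,\ldots,1),
\]
where the first component is the one given by $\kappa|_{\bF_\ell}$. As $j$ is a unit of $\cA(E)$, Lang's theorem provides $\omega\in\cA(E^s)^\times$, unique up to $A_\ell^\times$, such that
\[
\tau(\omega)=j\omega.
\]
By \eqref{eq:estimate}, $\omega$ lies in $\cA(\cO^s)$. For $n\geq0$ we put $u_n:=\tau^{-n}(j)^{q^n}\in\cA(\cO)$. One component of $u_n$ is $z^{q^n}-\zeta$ and the others are $1$. The elements $\zeta^{1/q^n}$ being distinct, we have
\begin{equation}\label{eq:un}
u_0=j,\qquad\tau(u_n)=u_{n-1}^q\quad(n\geq1),\qquad u_n\cA^b+u_{n'}\cA^b=\cA^b\quad(n\neq n').
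\end{equation}

If $E$ does not lie above $\ell$, we put $j=\omega=u_n=1$. In this case there is $a\in\ell$ with $|\kappa(a)|\geq1$, and the element $a\otimes1-1\otimes\kappa(a)$ of $\fj$ is the product of $\kappa(a)$ by a unit of $\cA(\cO)$. So in all cases $\fj\cA^b=j\cA^b$, and $\fj\cA(\cO)=j\cA(\cO)$ if $E$ lies above a finite place.

\begin{Definition}
We put $\bA_f:=\cA(\cO^s)[\omega^{-1}]$ and $\bA_g:=\bA_f[\varpi^{-1}]$.
\end{Definition}

These are $G_E$-stable subrings of $\cA(E^s)$, and $\tau(\bA_*)\subset\bA_*[j^{-1}]$ for $*\in\{f,g\}$. Another choice of $z$ multiplies $j$ by a unit of $\cA(\cO)$, hence $\omega$ by a unit of $\cA(\cO^s)$ by \eqref{eq:estimate}. So the two rings are canonical.

For $\rho<1$, let $|\sum a_iz^i|_\rho:=\sup|a_i|\rho^i$. This norm is multiplicative on the series which converge on the open unit disc, and it tends to $\|\cdot\|$ as $\rho\to1$.

\begin{Lemma}\label{lem:norm}
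If the components of $x\in\cA(\bar E)$ converge on the open unit disc, then $\|\omega x\|=\|x\|$. In particular, $\bA_f\cap\cA^b=\cA(\cO)$.
\end{Lemma}
\begin{proof}
The components of $j$ have norm $1$. By the relation $\tau(\omega)=j\omega$, the norms of the components of $\omega$ form a finite subset of $(0,1]$ which is stable under $\nu\mapsto\nu^q$. So they are all equal to $1$. It remains to let $\rho$ tend to $1$ in $|\omega x|_\rho=|\omega|_\rho|x|_\rho$, in each component.
\end{proof}

\begin{Lemma}\label{lem:solutions}
Let $x$ be a vector over $\cA(E^s)$ such that $\tau(x)=\Psi x+b$. If $\Psi$ has entries in $\cA(\cO)[j^{-1}]$ and $b$ in $\bA_f[j^{-1}]$, then $x$ has entries in $\bA_f$. The same holds with $\cA^b$ and $\bA_g$ in place of $\cA(\cO)$ and $\bA_f$.
\end{Lemma}
\begin{proof}
We have $\tau(\omega^hx)=(j^h\Psi)(\omega^hx)+(j\omega)^hb$. Apply \eqref{eq:estimate} with $h$ large.
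\end{proof}

\subsection{Galois invariants}
The next result rests on the imperfection of $E$. It is close in spirit to the full faithfulness of the Tate module of local shtukas, due to Anderson \cite{anderson2} and Hartl--Kim \cite{HK}.

\begin{Proposition}\label{prop:invariants}
Let $\cS:=\cA(\cO)[u_1^{-1},u_2^{-1},\ldots]$. Then $\bA_f^{G_E}=\cS$ and $\bA_g^{G_E}=\cS[\varpi^{-1}]$.
\end{Proposition}
\begin{proof}
The second equality follows from the first, which is clear unless $E$ lies above $\ell$. Assume that it does. In $\cA(\bar\cO)$ we have
\[
\omega=J_n\cdot\tau^{-n}(\omega),\qquad\text{where}\quad J_n:=\tau^{-1}(j)\cdots\tau^{-n}(j).
\]
For $n\geq1$, the element $\omega^{q^n}/u_n$ thus lies in $\cA(\bar\cO)\cap\cA(E^s)=\cA(\cO^s)$. This proves $\cS\subset\bA_f^{G_E}$.

Conversely, let $x\in\cA(E)$ and $h\geq0$ be such that $y:=\omega^hx$ lies in $\cA(\cO^s)$. Let $\rho_0>0$ be the least absolute value of the constant terms of the components of $\omega$. We now work in one component, without changing notation. The series $\tau^{-n}(\omega)$ has integral coefficients and a constant term of absolute value at least $\rho_0^{1/q^n}$. Its inverse therefore converges for $|z|<\rho_0^{1/q^n}$. Fix $\rho<1$. For $n$ large, $J_n^hx=y\,\tau^{-n}(\omega)^{-h}$ converges on the disc $|z|\leq\rho$.

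The polynomials $P\in\bar E[z]$ such that $Px$ converges on this disc form an ideal. Let $P_\rho$ be its monic generator; it divides $J_n^h$. We claim that $P_\rho\in E[z]$. Let $E'$ be a finite extension of $E$ which contains its coefficients, and let $\lambda:E'\to E$ be an $E$-linear retraction. The map $\lambda$ is bounded because $E$ is complete. Since $x$ has coefficients in $E$, the series $\lambda(P_\rho)x=\lambda(P_\rho x)$ converges on the disc. As $\lambda(P_\rho)$ is monic of the same degree as $P_\rho$, the two are equal.

Each root of $P_\rho$ is of the form $\zeta^{1/q^i}$ with $i\geq1$, and has multiplicity at most $h$. Such a root is purely inseparable over $E$, so its multiplicity is at least
\[
[E(\zeta^{1/q^i}):E]\geq q^i/v_E(\zeta).
\]
Hence $i\leq n_0$ for an integer $n_0$ which depends neither on $\rho$ nor on the component. It follows that $P_\rho$ divides $u:=(u_1\cdots u_{n_0})^h$ for every $\rho<1$. So all the components of $ux$ converge on the open unit disc. By Lemma \ref{lem:norm}, $\|ux\|=\|uy\|\leq1$. Therefore $ux\in\cA(\cO)$ and $x\in\cS$.
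\end{proof}

\subsection{The local conditions}
Let $T$ be a representation of $G_E$, and let $V=T\otimes_AK$. Since $G_E$ is compact, $\rH^1(E,V)=\rH^1(E,T)\otimes_AK$.

\begin{Definition}
For $*\in\{f,g\}$, we let $\rH^1_*(E,T)\subset\rH^1(E,T)$ consist of the classes of the $T$-valued cocycles of the form $\sigma\mapsto x-\sigma x$ with $x\in T\otimes_{A_\ell}\bA_*$. We put $\rH^1_*(E,V):=\rH^1_*(E,T)\otimes_AK$.
\end{Definition}

If $0\to T\to T_c\to A_\ell\to0$ is the extension defined by a class $c$, then $c\in\rH^1_*(E,T)$ if and only if $1$ lifts to a $G_E$-invariant element of $T_c\otimes_{A_\ell}\bA_*$.

\begin{Lemma}\label{lem:delta}
We have $\rH^1_*(E,T)=\delta\left((T\otimes_{A_\ell}\bA_*)^{G_E}[j^{-1}]\right)$.
\end{Lemma}
\begin{proof}
If $x\in T\otimes_{A_\ell}\bA_*$ and $x-\sigma x\in T$ for all $\sigma$, then $m:=x-\tau x$ is an invariant element of $T\otimes_{A_\ell}\bA_*[j^{-1}]$, and the cocycle has class $\delta(m)$. Conversely, for such an $m$, the solutions of $x-\tau x=m$ lie in $T\otimes_{A_\ell}\bA_*$ by Lemma \ref{lem:solutions}.
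\end{proof}

For a submodule $N$ of $D(T)$, we write $\langle\tau N\rangle$ for the $\cA(\cO)$-module spanned by $\tau(N)$.

\begin{Definition}\label{def:model}
Suppose that $E$ lies above a finite place. A \emph{model of $T$} is a finitely generated $\cA(\cO)$-submodule $N$ of $D(T)$ such that
\[
\langle\tau N\rangle\subset N[j^{-1}]\qquad\text{and}\qquad N\subset\langle\tau N\rangle[j^{-1},\varpi^{-1}].
\]
We let $\rH^1_\intg(E,T)$ be the sum of the modules $\delta(N[j^{-1}])$, where $N$ runs over the models of $T$.
\end{Definition}

\begin{Proposition}\label{prop:unramified}
If $E$ does not lie above $\ell$, then $\rH^1_f(E,T)$ is the kernel of the restriction to the inertia group $I_E$.
\end{Proposition}
\begin{proof}
Here $\bA_f=\cA(\cO^s)$. Compose the reduction $\cO^s\to\bar k$ with an $\bF$-linear retraction $\bar k\to\bF$. This gives an $I_E$-invariant $A_\ell$-linear retraction $\bA_f\to A_\ell$. So a class which splits over $\bA_f$ is trivial on $I_E$.

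Conversely, a class which is trivial on $I_E$ comes from a cocycle $c$ of $\Gal(\bar k|k)$ with values in $T^{I_E}$. Let $\phi$ be the Frobenius of $k$. The map $\id-\phi$ is surjective on $T^{I_E}\otimes_{A_\ell}\cA(\bar k)$, by Lang's theorem modulo $\ell$ and by completeness. If $c(\phi)=x-\phi x$, then $c(\sigma)=x-\sigma x$ for all $\sigma$ by continuity. We conclude as $\bar k\subset\cO^s$.
\end{proof}

\begin{Remark}\label{rmk:completed}
The period rings of \cite{hartl} and \cite{HK} are built on the completion $\mathbb{C}$ of $\bar E$. This would not do here. Take $A=\bF[t]$, $\ell=(t)$, $E$ above $\ell$ and $T=A_\ell$. We claim that \emph{every} class $\delta(m)$, where $m=\sum m_it^i\in E[\![t]\!]$, splits over $\cO_{\mathbb{C}}[\![t]\!][\omega^{-1}]$.

Let $P\subset\mathbb{C}^{G_E}$ be the completed perfection of $E$, and let $\wp(y)=y-y^q$. Every $y\in P$ is congruent to $y^{1/q}$ modulo $\wp(P)$, and it lies in $\wp(P)$ if $|y|<1$. So we can choose inductively $b_i\in P$ with $|b_i|\leq|\theta|^{-1/2}$ and $\sum_{n\leq i}\theta^{n-i}b_n\equiv m_i$ modulo $\wp(P)$. Then $a:=\sum_n\theta^{n+1}b_n$ is integral and $a\theta^{-i-1}\equiv m_i$ for all $i$. This means that $m=a/(\theta-t)+y-\tau y$ for some $y\in P[\![t]\!]$. If $\xi-\tau\xi=m$, then $x:=\xi-y$ defines the same cocycle as $\xi$, and $\|\omega x\|\leq1$ by the proof of Lemma \ref{lem:solutions}.
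\end{Remark}

\section{The regulator over a local function field}\label{sec:local}
In this section $\uM$ is an $A$-motive over $E$, with no assumption on its reduction, and $T=\rT_\ell\uM$, $V=\rV_\ell\uM$. We first express the three local conditions in terms of $\uM$. We then compare them with extension modules.

\subsection{Bounded classes}
Let $M^b:=M\otimes_{A\otimes E}\cA^b\subset\hat M$. This is a free $\cA^b$-module, on which $\tau_M$ is given by a matrix $\Psi\in\GL_r(\cA^b[j^{-1}])$. We put $M^b_n:=M^b[(u_1\cdots u_n)^{-1}]$ for $n\geq0$, and $M^b_\cS:=\bigcup_nM^b_n$. By \eqref{eq:un},
\begin{equation}\label{eq:descent}
\tau_M(M^b_n)\subset M^b_{n-1}[j^{-1}]\qquad\text{and}\qquad M^b_n\cap M^b_{n-1}[j^{-1}]=M^b_{n-1}\qquad(n\geq1).
\end{equation}

\begin{Theorem}\label{thm:bounded}
The map $\delta$ induces an isomorphism $M^b[j^{-1}]/(\id-\tau_M)M^b\to\rH^1_g(E,T)$. Moreover, if $x\in\hat M$ and $x-\tau_Mx\in M^b[j^{-1}]$, then $x\in M^b$.
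\end{Theorem}

The proof uses two lemmas.

\begin{Lemma}\label{lem:comparison}
We have $T\otimes_{A_\ell}\bA_g=M^b\otimes_{\cA^b}\bA_g$, and $(T\otimes_{A_\ell}\bA_g)^{G_E}=M^b_\cS$.
\end{Lemma}
\begin{proof}
Let $\Upsilon\in\GL_r(\cA(E^s))$ express a basis of $T$ in the basis of $M^b$, as allowed by \ref{G2}. Then $\Upsilon=\Psi\tau(\Upsilon)$, that is, $\tau(\Upsilon)=\Psi^{-1}\Upsilon$ and $\tau(\Upsilon^{-1})=\Upsilon^{-1}\Psi$. By Lemma \ref{lem:solutions}, $\Upsilon\in\GL_r(\bA_g)$. The second equality follows from Proposition \ref{prop:invariants}.
\end{proof}

\begin{Lemma}\label{lem:poles}
We have $M^b_\cS[j^{-1}]=M^b[j^{-1}]+(\id-\tau_M)M^b_\cS$.
\end{Lemma}
\begin{proof}
Let $m\in M^b_n[j^{-1}]$ with $n\geq1$. The elements $u_n$ and $u_0\cdots u_{n-1}$ are comaximal in $\cA^b$, so $m=m'+y$ with $m'\in M^b_{n-1}[j^{-1}]$ and $y\in M^b[u_n^{-1}]$. Then $m-(\id-\tau_M)y=m'+\tau_My$ lies in $M^b_{n-1}[j^{-1}]$ by \eqref{eq:descent}. We conclude by induction on $n$.
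\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Lemmas \ref{lem:delta}, \ref{lem:comparison} and \ref{lem:poles} give $\rH^1_g(E,T)=\delta(M^b[j^{-1}])$. Injectivity follows from the second assertion, which we now prove. Let $x\in\hat M$ be such that $m:=x-\tau_Mx$ lies in $M^b[j^{-1}]$. By Lemmas \ref{lem:solutions} and \ref{lem:comparison}, $x$ lies in $(T\otimes_{A_\ell}\bA_g)^{G_E}$, hence in some $M^b_n$. If $n\geq1$, the equality $x=m+\tau_Mx$ and \eqref{eq:descent} show that $x\in M^b_{n-1}$. So $x\in M^b$.
\end{proof}

Away from $\ell$, the condition $\rH^1_g$ can be read on the upper ramification filtration $(G_E^u)_u$. We say that a class $c$ has \emph{finite conductor} if some $G_E^u$ acts trivially on $T_c$. The next proposition is not used in the proofs of the main theorems. For Tate modules of Drinfeld modules, the finiteness of the conductor is studied in \cite{mornev} and \cite{MP}. The proof below combines a variant of Fontaine's method for bounding ramification \cite{fontaine} with the trace argument of Coates--Greenberg \cite{CG}.

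\begin{Proposition}\label{prop:conductor}
Suppose that $E$ does not lie above $\ell$. A class $c\in\rH^1(E,T)$ lies in $\rH^1_g(E,T)$ if and only if it has finite conductor.
\end{Proposition}
\begin{proof}
Let $E_n$ be the Galois extension of $E$ cut out by $T_c/\ell^n$, with group $\Gamma_n$, valuation ring $\cO_n$ and different $\fD_n$. By \cite[IV, Prop.~4]{serre}, rewritten in the upper numbering,
\[
v_E(\fD_n)=\int_{-1}^{\infty}\left(1-\frac{1}{\#\Gamma_n^u}\right)du.
\]
The integrand is either $0$ or between $1/2$ and $1$. So $c$ has finite conductor if and only if $v_E(\fD_n)$ is bounded.

Suppose that $v_E(\fD_n)\leq b$ for all $n$, with $b$ an integer. Then $\varpi^b$ is the trace of some $y\in\cO_n$ \cite[III, Prop.~7]{serre}. If $e\in T_c$ lifts $1$, then $\sum_{\sigma\in\Gamma_n}\sigma e\otimes\sigma y$ is an invariant element of $(T_c/\ell^n)\otimes\cO_n$ which lifts $\varpi^b$. Such lifts form a nonempty compact set for each $n$, so there is a compatible system of them. Its limit is an invariant lift of $\varpi^b$ in $T_c\otimes_{A_\ell}\bA_f$. Hence $c\in\rH^1_g(E,T)$.

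Conversely, let $c=\delta(m)$ with $m\in M^b$. Then $T_c$ is the module of fixed points of the Frobenius with matrix $\left(\begin{smallmatrix}\Psi&m\\0&1\end{smallmatrix}\right)\in\GL_{r+1}(\cA^b)$. Using a basis of $A/\ell^n$ over $\bF$, we identify $T_c/\ell^n$ with the set of solutions in $E^s$ of a system $x^{(q)}=\Theta x$. Here $x^{(q)}$ is the vector of $q$th powers, and the matrices $\Theta^{\pm1}$ have entries in $E$ which are bounded independently of $n$. After multiplying $x$ by a power of $\varpi$, we may assume that $\Theta$ and $\varpi^b\Theta^{-1}$ have entries in $\cO$, with $b\geq1$ independent of $n$. The coordinates of the solutions are then integral. They generate an $\cO$-algebra $B$ with $B[\varpi^{-1}]=E_n$.

Let $\vartheta:E\to E[\![\varepsilon]\!]$ be the substitution $\varpi\mapsto\varpi+\varpi^{2b}\varepsilon$. By separability, it extends uniquely to a ring morphism $E_n\to E_n[\![\varepsilon]\!]$ which is the identity modulo $\varepsilon$. For a solution $x$, the vector $w:=\vartheta(x)-x$ vanishes modulo $\varepsilon$ and satisfies
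\[
w=\vartheta(\Theta^{-1})\left(w^{(q)}-(\vartheta(\Theta)-\Theta)x\right).
\]
The matrix $\vartheta(\Theta)-\Theta$ has entries in $\varpi^{2b}\cO[\![\varepsilon]\!]$, and $\vartheta(\Theta^{-1})$ in $\varpi^{-b}\cO[\![\varepsilon]\!]$. By induction on the degree in $\varepsilon$, the coefficients of $w$ lie in $\varpi^b\cO_n$. Hence $\vartheta(B)\subset\cO_n[\![\varepsilon]\!]$. As this last ring is normal, $\vartheta(\cO_n)\subset\cO_n[\![\varepsilon]\!]$. The coefficient of $\varepsilon$ then shows that $\varpi^{2b}\,d\varpi_n/d\varpi\in\cO_n$ for a uniformizer $\varpi_n$ of $E_n$. Since $d\varpi/d\varpi_n$ generates $\fD_n$, we get $v_E(\fD_n)\leq2b$.
\end{proof}

\subsection{Maximal models from Galois representations}
For the rest of this section, $E$ lies above a maximal ideal $\fm$ of $A$, which may be equal to $\ell$. Let $L:=M_\cO$ be the maximal model, and let $\hat L:=L\otimes_{A\otimes\cO}\cA(\cO)$ be its $\ell$-adic completion. It is a free $\cA(\cO)$-module with $\hat L[\varpi^{-1}]=M^b$. We put $\hat L_\cS:=\hat L\otimes_{\cA(\cO)}\cS$. For $\ell\neq\fm$, the next theorem is a variant of the description of $L$ by Frobenius spaces in \cite[\S 4.2]{gazda}. That method is not available at $\ell=\fm$.

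\begin{Theorem}\label{thm:model}
We have $M^b\cap(T\otimes_{A_\ell}\bA_f)=\hat L$ and $(T\otimes_{A_\ell}\bA_f)^{G_E}=\hat L_\cS$. The module $\hat L$ is a model of $T$, and it contains all the others.
\end{Theorem}

We first show that the maximality of $L$ survives completion. The rings $\cO/\varpi^c$ are finite, so $\cA(\cO)/\varpi^c=A_\ell\otimes(\cO/\varpi^c)$. Consequently,
\begin{equation}\label{eq:polar}
M^b/\hat L=(M/L)\otimes_AA_\ell,\qquad M^b[j^{-1}]/\hat L[j^{-1}]=\left(M[\fj^{-1}]/L[\fj^{-1}]\right)\otimes_AA_\ell.
\end{equation}
As $L$ is projective, $M/L$ is a direct summand of a power of $A\otimes(E/\cO)$. So it has no $A$-torsion. We put
\[
Q:=(M/L)\otimes_AK,\qquad Q_\ell:=Q\otimes_KK_\ell=(M^b/\hat L)\otimes_AK.
\]
For a nonzero $t\in\fm$, the element $t-\theta\in\fj$ acts bijectively on $Q$, because $t$ does and $\theta$ is locally nilpotent. Hence $Q=Q[\fj^{-1}]$, and $\tau_M$ induces a $K$-linear endomorphism of $Q$. For the same reason, each $u_n$ acts bijectively on $Q_\ell$. The projection $M^b\to Q_\ell$ therefore extends to an $\cA(\cO)$-linear map
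\[
\pi:M^b_\cS[j^{-1}]\longrightarrow Q_\ell.
\]
It satisfies $\pi(\tau_Mx)=\tau_M\pi(x)$ for $x\in M^b_\cS$, as one sees by clearing denominators. It vanishes on $\hat L_\cS[j^{-1}]$. Its kernel on $M^b$ is $\hat L$, and its kernel on $M^b[j^{-1}]$ is $\hat L[j^{-1}]$.

\begin{Lemma}\label{lem:stable}
No nonzero finite-dimensional $K_\ell$-subspace of $Q_\ell$ is stable by $\tau_M$.
\end{Lemma}
\begin{proof}
The space $Q$ is the union of the finite-dimensional subspaces $Q_c:=(\varpi^{-c}L/L)\otimes_AK$. Let
\[
Q'_c:=\{x\in Q_c~|~\tau_M^nx\in Q_c\text{ for all }n\geq0\}.
\]
This is the common kernel of a family of $K$-linear maps $Q_c\to Q/Q_c$, and finitely many of them suffice. So its formation commutes with the extension of scalars to $K_\ell$, and it is enough to prove that $Q'_c=0$.

The space $Q'_c$ is an $A\otimes\cO$-submodule of $Q$ which is stable by $\tau_M$. Its inverse image $L'$ in $M$ satisfies $L\subset L'\subset\varpi^{-c}L$, because $M/\varpi^{-c}L$ has no $A$-torsion. If $h$ is such that $\fj^h\tau_M(M)\subset M$, then $\fj^h\tau_M(L')\subset L'$. So $L'$ is a model of $\uM$, and $L'=L$ by maximality. As the image of $L'$ spans $Q'_c$, this space is zero.
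\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
That $\hat L$ is a model of $T$ follows from \ref{G3} and the invertibility of $\Psi$. Let $N$ be any model of $T$, with generators $x_1,\ldots,x_s$. Each $\tau x_i$ is a combination of the generators with coefficients in $\cA(\cO)[j^{-1}]$. Applying Lemma \ref{lem:solutions} to each coordinate of $(x_1,\ldots,x_s)$ in a basis of $T$, we find that $N\subset T\otimes_{A_\ell}\bA_f$. By Lemma \ref{lem:comparison}, $N$ then lies in some $M^b_n$. If $n\geq1$, the inclusion $N\subset\langle\tau N\rangle[j^{-1},\varpi^{-1}]$ and \eqref{eq:descent} give $N\subset M^b_{n-1}$. So every model of $T$ is contained in
\[
\Lambda:=M^b\cap(T\otimes_{A_\ell}\bA_f).
\]

Let us show that the inclusion $\hat L\subset\Lambda$ is an equality. By Lemma \ref{lem:comparison}, there is $c\geq0$ with $\varpi^cT\subset\hat L\otimes_{\cA(\cO)}\bA_f$. In a basis of $\hat L$, the elements of $\varpi^c\Lambda$ thus have coordinates in $\bA_f\cap\cA^b$, which is $\cA(\cO)$ by Lemma \ref{lem:norm}. Hence $\Lambda\subset\varpi^{-c}\hat L$. By definition of $\Lambda$, we also have $\tau_M\Lambda\subset\Lambda[j^{-1}]$. So $\pi(\Lambda)$ spans a finite-dimensional subspace of $Q_\ell$ which is stable by $j$, hence by $j^{-1}$ and by $\tau_M$. By Lemma \ref{lem:stable}, $\pi(\Lambda)=0$, that is, $\Lambda=\hat L$.

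Finally, Lemma \ref{lem:comparison} and the inclusion $\cS\subset\bA_f$ show that $(T\otimes_{A_\ell}\bA_f)^{G_E}$ is obtained from $\Lambda$ by inverting $u_1,u_2,\ldots$
\end{proof}

\subsection{The integral part}
We now complete the proof of Theorem \ref{mthm:local}.

\begin{Theorem}\label{thm:local}
For every maximal ideal $\ell$ of $A$, the following hold.
\begin{enumerate}[label=$(\roman*)$]
\item\label{item:int} The map $\delta$ induces an isomorphism $\hat L[j^{-1}]/(\id-\tau_M)\hat L\to\rH^1_\intg(E,T)$.
\item\label{item:f} We have $\rH^1_\intg(E,T)\subset\rH^1_f(E,T)$. The quotient is torsion, and it is zero if $\ell\neq\fm$.
\item\label{item:quotient} The regulator induces an isomorphism
\[
\left(\Ext^1_{\cM_E}(\one,\uM)/\Ext^1_\cO(\one,\uM)\right)\otimes_AA_\ell\stackrel{\sim}{\longrightarrow}\rH^1_g(E,T)/\rH^1_\intg(E,T).
\]
\item\label{item:span} The images of $\Ext^1_\cO(\one,\uM)$ and $\Ext^1_{\cM_E}(\one,\uM)$ span $\rH^1_\intg(E,T)$ and $\rH^1_g(E,T)$ over $A_\ell$.
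\end{enumerate}
\end{Theorem}

For the last point we need an approximation lemma.

\begin{Lemma}\label{lem:approximation}
Let $N$ be a finitely generated $A\otimes\cO$-module with $L+\tau_M(\tau^*L)\subset N\subset L[\fj^{-1}]$, and let $\hat N\subset\hat L[j^{-1}]$ be its $\ell$-adic completion. Then
\[
\varpi\hat N=\varpi N+(\id-\tau_M)(\varpi\hat L)\qquad\text{and}\qquad\hat N=A_\ell\cdot N+(\id-\tau_M)\hat L.
\]
\end{Lemma}
\begin{proof}
The module $N/L$ is killed by a power of $\fj$, so it is finite over $\cO$. Its $\ell$-adic completion $\hat N/\hat L$ equals $N/L$ if $\ell=\fm$, and is zero otherwise. Hence $\hat N=P+\hat L$ for a finitely generated $\cO$-submodule $P$ of $N$. Starting from $m_0\in\varpi\hat N$, we define $m_n\in\varpi^{q^n}\hat N$ inductively: we write
\[
m_n=p_n+x_n\quad\text{with}\quad p_n\in\varpi^{q^n}P,\ x_n\in\varpi^{q^n}\hat L,
\]
and we put $m_{n+1}:=\tau_Mx_n$. The modules $P$, $\hat L$ and $\hat N$ are $\varpi$-adically complete, and $m_0=\sum p_n+(\id-\tau_M)\sum x_n$. This gives the first equality. The second follows, since $\hat N/\varpi\hat N=(N/\varpi N)\otimes_AA_\ell$.
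\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
\ref{item:int} Surjectivity follows from Theorem \ref{thm:model}. Let $x\in\hat M$ be such that $x-\tau_Mx\in\hat L[j^{-1}]$. Then $x\in M^b$ by Theorem \ref{thm:bounded}, and $x\in T\otimes_{A_\ell}\bA_f$ by Lemma \ref{lem:solutions}. So $x\in\hat L$ by Theorem \ref{thm:model}.

\ref{item:f} By Lemma \ref{lem:delta} and Theorem \ref{thm:model}, $\rH^1_f(E,T)=\delta(\hat L_\cS[j^{-1}])$. This gives the inclusion, and the equality for $\ell\neq\fm$. Let $m\in\hat L_\cS[j^{-1}]$. By Lemma \ref{lem:poles}, $m=m'+(\id-\tau_M)y$ with $m'\in M^b[j^{-1}]$ and $y\in M^b_\cS$. Choose a nonzero $a\in A$ and $y'\in M^b$ such that $\pi(ay)=\pi(y')$. The element $m'':=am'+(\id-\tau_M)y'$ of $M^b[j^{-1}]$ satisfies $\pi(m'')=a\pi(m)=0$. So $m''\in\hat L[j^{-1}]$, and $a\delta(m)=\delta(m'')$ lies in $\rH^1_\intg(E,T)$.

\ref{item:quotient} By \ref{G1} and \ref{G3}, the quotient of extension modules is the cokernel of
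\[
\id-\tau_M:M/L\longrightarrow M[\fj^{-1}]/L[\fj^{-1}].
\]
By Theorem \ref{thm:bounded} and \ref{item:int}, the target is the cokernel of $\id-\tau_M:M^b/\hat L\to M^b[j^{-1}]/\hat L[j^{-1}]$. We conclude by \eqref{eq:polar}.

\ref{item:span} The first assertion follows from Lemma \ref{lem:approximation} with $N=\fj^{-h}L$ and $h$ large. The second follows from the first and \ref{item:quotient}.
\end{proof}

\begin{Corollary}\label{cor:criterion}
Let $e\in\Ext^1_{\cM_E}(\one,\uM)$. Then $e$ is integral if and only if $r_\ell(e)\in\rH^1_\intg(E,\rT_\ell\uM)$ for all $\ell$. For any one $\ell$, a nonzero multiple of $e$ is integral if and only if $r_\ell(e)\in\rH^1_f(E,\rV_\ell\uM)$.
\end{Corollary}
\begin{proof}
An element of an $A$-module $Y$ is zero if and only if it vanishes in every $Y\otimes_AA_\ell$. It is torsion if and only if it vanishes in one $Y\otimes_AK_\ell$. Now use \ref{item:f} and \ref{item:quotient}.
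\end{proof}

\begin{Example}
The prime $\fm$ cannot be left out of the first criterion. Let $A=\bF[t]$, $E=\bF(\!(\theta)\!)$ and $\uM=\one$, so that $\fm=(t)$ and $L=\cO[t]$. Put $f:=(\theta-t)^{-1}-(\theta-t)^{-q}\in L[\fj^{-1}]$. Its value at $t=0$ is $(\id-\tau)(\theta^{-1})$, so $f=(\id-\tau)(\theta^{-1})+tm$ with $m\in M[\fj^{-1}]$. Then $t\,\iota(m)=\iota(f)$ is integral, and $\iota(m)$ satisfies the criterion at every $\ell\neq\fm$. If $\iota(m)$ were integral, there would be $x\in E[t]$ with $(\id-\tau)(\theta^{-1}+tx)\in L[\fj^{-1}]$. This is impossible, because the Gauss norm of this element is $\|\theta^{-1}+tx\|^q>1$.
\end{Example}

\subsubsection*{Comparison with crystalline extensions}
Suppose that $\ell=\fm$. A \emph{local shtuka} is a finite free $\cA(\cO)$-module $N$ with an isomorphism $(\tau^*N)[j^{-1}]\to N[j^{-1}]$. One recovers the usual definition by passing to the first component of $\cA(\cO)$ \cite[Ex.~2.2]{HK}. Its Tate module $\rT N$ is defined as in \ref{G2}. Following \cite{HK}, a representation over $K_\ell$ is \emph{crystalline} if it is isomorphic to some $\rT N\otimes_AK$. Recall that $\uM$ has \emph{good reduction} if $\tau_M(\tau^*L)[\fj^{-1}]=L[\fj^{-1}]$.

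\begin{Proposition}\label{prop:crystalline}
Suppose that $\ell=\fm$ and that $\uM$ has good reduction. A class $c\in\rH^1(E,V)$ lies in $\rH^1_f(E,V)$ if and only if the corresponding extension $V_c$ is crystalline.
\end{Proposition}
\begin{proof}
If $c\in\rH^1_f(E,V)$, a nonzero multiple of $c$ equals $\delta(m)$ with $m\in\hat L[j^{-1}]$, by Theorem \ref{thm:local}. Then $V_c$ comes from the local shtuka $\hat L\oplus\cA(\cO)$ with Frobenius $\left(\begin{smallmatrix}\tau_M&m\\0&1\end{smallmatrix}\right)$.

Conversely, let $V_c=\rT N\otimes_AK$. As in Lemma \ref{lem:comparison}, Lemma \ref{lem:solutions} gives $\rT N\otimes_{A_\ell}\bA_f=N\otimes_{\cA(\cO)}\bA_f$. A nonzero multiple of the projection $V_c\to K_\ell$ maps $\rT N$ onto $A_\ell$. It induces an equivariant surjection $N\otimes_{\cA(\cO)}\bA_f\to\bA_f$. The image of the invariants is an ideal $I$ of $\cS$ with $I\bA_f=\bA_f$, and it suffices to show that $I=\cS$. We work in one component. The ring $\cS[\varpi^{-1}]$ is principal, and a generator of $I[\varpi^{-1}]$ is a unit of $\bA_g$, hence of $\bA_g^{G_E}=\cS[\varpi^{-1}]$. So $I$ contains a power of $\varpi$. On the other hand $\cS/\varpi=k(\!(z)\!)$ is a field, and $I\not\subset\varpi\cS$ because $\varpi^{-1}\notin\bA_f$ by Lemma \ref{lem:norm}. So $I+\varpi\cS=\cS$, and therefore $I=\cS$.
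\end{proof}

\subsection{The case of negative weights}
In this subsection $\ell$ varies, and we write $\hat L_\ell$ for $\hat L$.

\begin{Theorem}\label{thm:negative}
If the weights of $\uM$ are all negative, the map $\Ext^1_\cO(\one,\uM)\to\prod_\ell\rH^1_\intg(E,\rT_\ell\uM)$ is an isomorphism, and the product of the factors with $\ell\neq\fm$ is finite.
\end{Theorem}
\begin{proof}
Consider the complexes, in degrees zero and one,
\[
X:=\left[L\xrightarrow{\id-\tau_M}L[\fj^{-1}]\right],\qquad X_\ell:=\left[\hat L_\ell\xrightarrow{\id-\tau_M}\hat L_\ell[\fj^{-1}]\right].
\]
By \ref{G3} and Theorem \ref{thm:local}\ref{item:int}, it suffices to study the morphism $X\to\prod_\ell X_\ell$. The multiples of $\varpi$ form subcomplexes $\varpi X$ and $\varpi X_\ell$. We show that the morphism is a quasi-isomorphism on the subcomplexes and on the quotients.

Let $t$ generate a power of $\fm$. The module $L$ is finite projective over $\cO[t]$, hence free \cite{quillen}. We fix a basis, so that $L=\cO[t]^s$ and $\hat L_\fm=\cO[\![t]\!]^s$. The entries of the matrices $\Phi_n$ lie in the ring $B$ obtained from $\cO[t]$ by inverting all the $t-\theta^{q^i}$, $i\geq0$. Since $|\theta|<1$, the inverse of $t-\theta^{q^i}$ lies in $t^{-1}k[t^{-1}][\![\varpi]\!]$. So both $B$ and $\cO[\![t]\!]$ are subrings of $k(\!(t)\!)[\![\varpi]\!]$, compatibly with $\tau$. An element of $B$ of degree at most $d$ lies in $t^dk[t^{-1}][\![\varpi]\!]$.

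\emph{The subcomplexes.} For $\ell\neq\fm$, the map $\tau_M$ is a $\varpi$-adically topologically nilpotent endomorphism of $\varpi\hat L_\ell$. So $\varpi X_\ell$ is acyclic. It remains to consider $\varpi X\to\varpi X_\fm$. This map is surjective on $\rH^1$ by Lemma \ref{lem:approximation}. Let $x\in\varpi\hat L_\fm$ be such that $m:=x-\tau_Mx$ lies in $\varpi L[\fj^{-1}]$. In $k(\!(t)\!)[\![\varpi]\!]^s$ we have the $\varpi$-adically convergent expansion
\[
x=\sum_{n\geq0}\Phi_n\,\tau^n(m).
\]
Taking $m=0$ shows that both complexes have trivial $\rH^0$. In general, by Lemma \ref{lem:weights}, the terms of the sum have degree at most some $d$. So the entries of $x$ lie in $t^dk[t^{-1}][\![\varpi]\!]\cap\varpi\cO[\![t]\!]\subset\varpi\cO[t]$. Hence $x\in\varpi L$, which proves injectivity on $\rH^1$.

\emph{The quotients.} Let $\bar X:=X/\varpi X$. As in \eqref{eq:polar}, $X_\ell/\varpi X_\ell=\bar X\otimes_AA_\ell$. The complex $\bar X[t^{-1}]$ is given by the endomorphism $x\mapsto x-\bar\Phi\,\tau(x)$ of $k[t,t^{-1}]^s$, where the bar denotes reduction modulo $\varpi$. An element $x$ of its kernel satisfies $x=\bar\Phi_n\tau^n(x)$ for all $n$, so it is zero by Lemma \ref{lem:weights}. An injective endomorphism of a finite free $\bF[t,t^{-1}]$-module has finite cokernel. So the cohomology modules of $\bar X$ are torsion, and their prime-to-$\fm$ parts are finite. Such a module $H$ is equal to $\prod_\ell H\otimes_AA_\ell$. This proves both assertions.
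\end{proof}

The last sentence of Theorem \ref{mthm:negative} follows from Theorem \ref{thm:local}\ref{item:f}.

\begin{Remark}
One cannot allow the weight zero. For $\uM=\one$, the map from $\Ext^1_\cO(\one,\one)$ to $\rH^1_\intg(E,A_\ell)\cong A_\ell$, for $\ell\neq\fm$, factors through the countable module $\rH^1(\bar X)$. So it is not surjective.
\end{Remark}

\section{The regulator over a global function field}\label{sec:global}
Let $F$ be a finite extension of $K$. The letter $v$ denotes any place of $F$, and $\fp$ a finite one. We put $F_\infty:=\prod_{v\mid\infty}F_v$. Let $\uM$ be an $A$-motive over $F$, with maximal model $L:=M_{\cO_F}$, and let $T=\rT_\ell\uM$ and $V=\rV_\ell\uM$. The objects of Section \ref{sec:local} attached to the base change of $\uM$ to $F_v$ carry the index $v$.

Let $R=\cO_F[S^{-1}]$ be the ring of elements of $F$ which are integral at the finite places outside a set $S$. The cases $R=\cO_F$ and $R=F$ are allowed. As in \cite[\S 4.4]{gazda}, $\Ext^1_R(\one,\uM)$ is the module of extensions which are integral at every maximal ideal of $R$.

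\begin{Definition}
We let $\rH^1_g(F,T)$ consist of the classes $c\in\rH^1(F,T)$ which are unramified at almost all places and satisfy $c_v\in\rH^1_g(F_v,T)$ for all $v$. We define $\rH^1_g(F,V)$ in the same way, and we put
\begin{align*}
\rH^1_\intg(R,T)&:=\{c\in\rH^1_g(F,T)~|~c_\fp\in\rH^1_\intg(F_\fp,T)\text{ for all }\fp\notin S\},\\
\rH^1_f(R,V)&:=\{c\in\rH^1_g(F,V)~|~c_\fp\in\rH^1_f(F_\fp,V)\text{ for all }\fp\notin S\}.
\end{align*}
\end{Definition}

\begin{Theorem}\label{thm:global}
The regulator induces isomorphisms
\[
\Ext^1_R(\one,\uM)\otimes_AA_\ell\stackrel{\sim}{\longrightarrow}\rH^1_\intg(R,T),\qquad\Ext^1_R(\one,\uM)\otimes_AK_\ell\stackrel{\sim}{\longrightarrow}\rH^1_f(R,V).
\]
\end{Theorem}

The idea is to represent a class by an element of $\hat M$ which is bounded at all places at once. Such an element is algebraic, because Riemann--Roch spaces are finite. Two lemmas make this precise.

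\begin{Lemma}\label{lem:adelic}
Let $N$ be a finite projective $A\otimes\cO_F$-module. For an $\cO_F$-algebra $B$, put $N(B):=N\otimes_{A\otimes\cO_F}\cA(B)$. Put also $N^b_v:=N\otimes_{A\otimes\cO_F}\cA^b(F_v)$.
\begin{enumerate}[label=$(\alph*)$]
\item\label{item:algebraic} The module $(N\otimes_{\cO_F}F)\otimes_AA_\ell$ is identified with the set of $x\in N(F)$ which lie in $N^b_v$ for all $v$ and in $N(\cO_\fp)$ for almost all $\fp$.
\item\label{item:glue} Let $x_v\in N(F_v)$ be given for all $v$. Assume that, for each $n$, $x_\fp\in N(\cO_\fp)+\ell^nN(F_\fp)$ for almost all $\fp$. Then there is $x\in N(F)$ such that $x-x_\fp\in N(\cO_\fp)$ for all $\fp$, and $x-x_v\in N^b_v$ for all $v\mid\infty$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Both statements pass to finite direct sums and to direct summands, so we may take $N=A\otimes\cO_F$. A basis of $\bF_\ell$ over $\bF$ and the powers of $z$ identify $\cA(B)$ with the set of sequences in $B$. The subset $A_\ell\otimes F$ of $\cA(F)$ then consists of the sequences whose terms span a finite-dimensional $\bF$-vector space. The conditions in \ref{item:algebraic} say that the poles of all the terms are bounded by one divisor, which is equivalent.

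For \ref{item:glue}, recall that $\cO_F$ is cocompact in $F_\infty$. With strong approximation, this gives a bounded subset $Z$ of $F_\infty$ such that every adele of $F$ lies in $F+(Z\times\prod_\fp\cO_\fp)$. By assumption, the $i$th terms of the sequences $x_v$ form an adele for each $i$. We take for the $i$th term of $x$ the element of $F$ in such a decomposition.
\end{proof}

We call a finite place $\fp$ \emph{good} if $\fp\nmid\ell$ and $\uM$ has good reduction at $\fp$. Almost all places are good, because the cokernel of $\tau_M:(\tau^*L)[\fj^{-1}]\to L[\fj^{-1}]$ is killed by a nonzero element of $\cO_F$. At a good place the matrix of $\tau_M$ on $\hat L_\fp$ lies in $\GL_r(\cA(\cO_\fp))$, and $T$ is unramified.

\begin{Lemma}\label{lem:good}
Let $\fp$ be good, let $n\geq1$ and let $x\in\hat M_\fp$. If $x-\tau_Mx$ lies in $\hat L_\fp+\ell^n\hat M_\fp$, then so does $x$. If $x-\tau_Mx$ lies in $\hat L_\fp$, then so does $x$.
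\end{Lemma}
\begin{proof}
Let $\nu$ be the norm of the truncation of $x$ modulo $\ell^n$, in a basis of $\hat L_\fp$. The truncation of $\tau_Mx$ has norm $\nu^q$. If $\nu>1$, that of $x-\tau_Mx$ thus has norm $\nu^q>1$. This proves the first assertion, and the second follows by letting $n$ vary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
We first take $R=F$. By \ref{G1} and \ref{G2}, the map to consider is
\begin{equation}\label{eq:global}
\delta:\frac{M[\fj^{-1}]\otimes_AA_\ell}{(\id-\tau_M)(M\otimes_AA_\ell)}\longrightarrow\frac{\hat M}{(\id-\tau_M)\hat M}=\rH^1(F,T).
\end{equation}
By Lemma \ref{lem:adelic}\ref{item:algebraic}, applied to the modules $\fj^{-h}L$, we may view $M[\fj^{-1}]\otimes_AA_\ell$ inside $\hat M$. Each of its elements lies in $M^b_v[\fj^{-1}]$ for all $v$, and in $\hat L_\fp$ for almost all $\fp$. By Theorems \ref{thm:bounded} and \ref{thm:local} and Proposition \ref{prop:unramified}, the image of \eqref{eq:global} lies in $\rH^1_g(F,T)$.

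\emph{Injectivity.} Let $x\in\hat M$ be such that $x-\tau_Mx\in M[\fj^{-1}]\otimes_AA_\ell$. Then $x\in M^b_v$ for all $v$ by Theorem \ref{thm:bounded}, and $x\in\hat L_\fp$ for almost all $\fp$ by Lemma \ref{lem:good}. So $x\in M\otimes_AA_\ell$ by Lemma \ref{lem:adelic}\ref{item:algebraic}.

\emph{Surjectivity.} Let $m\in\hat M$ be such that $\delta(m)\in\rH^1_g(F,T)$. By Theorem \ref{thm:bounded}, we can write for each $v$
\[
m=m_v+(\id-\tau_M)x_v,\qquad\text{with}\quad m_v\in M^b_v[\fj^{-1}],\ x_v\in\hat M_v.
\]
By Proposition \ref{prop:unramified} and Theorem \ref{thm:local}, we may take $m_\fp\in\hat L_\fp$ for almost all $\fp$. For each $n$, the class of $m$ in $\hat M/\ell^n\hat M=M/\ell^nM$ is integral at almost all $\fp$. By Lemma \ref{lem:good}, the family $(x_v)_v$ therefore satisfies the assumption of Lemma \ref{lem:adelic}\ref{item:glue} for $N=L$. Let $x\in\hat M$ be the resulting element, and consider
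\[
m':=m-(\id-\tau_M)x=m_v+(\id-\tau_M)(x_v-x).
\]
It lies in $M^b_v[\fj^{-1}]$ for all $v$, and in $\hat L_\fp$ for almost all $\fp$. Inverting $\fj$ only matters at the finitely many places above $\ell$, so there is one $h$ with $m'\in\fj^{-h}M^b_v$ for all $v$. By Lemma \ref{lem:adelic}\ref{item:algebraic} for $N=\fj^{-h}L$, we get $m'\in\fj^{-h}M\otimes_AA_\ell$. As $\delta(m')=\delta(m)$, the map \eqref{eq:global} is an isomorphism onto $\rH^1_g(F,T)$.

\emph{General $R$.} An extension is integral at almost all places, so $\Ext^1_R(\one,\uM)$ is the kernel of a map
\[
\Ext^1_{\cM_F}(\one,\uM)\longrightarrow\bigoplus_{\fp\notin S}\Ext^1_{\cM_{F_\fp}}(\one,\uM_\fp)/\Ext^1_{\cO_\fp}(\one,\uM_\fp).
\]
We tensor with the flat $A$-module $A_\ell$. By the case $R=F$ and Theorem \ref{thm:local}\ref{item:quotient}, the kernel becomes $\rH^1_\intg(R,T)$.

It remains to see that $\rH^1_f(R,V)=\rH^1_\intg(R,T)\otimes_AK$. The inclusion $\supset$ follows from Theorem \ref{thm:local}\ref{item:f}. Let $c\in\rH^1(F,T)$ have its image in $\rH^1_f(R,V)$. At a good place, the module $\rH^1(I_{F_\fp},T)=\Hom(I_{F_\fp},T)$ has no torsion. So $c$ is unramified, hence lies in $\rH^1_\intg(F_\fp,T)$, at almost all $\fp$. By Theorem \ref{thm:local}\ref{item:f}, a nonzero multiple of $c$ satisfies the required conditions at the finitely many other places.
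\end{proof}

\begin{Remark}
The condition at the infinite places is needed. Let $A=\bF[t]$, $F=\bF(\theta)$, $\uM=\one$ and $\ell=(t)$. The class $\delta(\sum_i\theta^{iq+1}t^i)$ lies in $\rH^1_\intg$ at every finite place. At infinity, its $i$th coefficient is an Artin--Schreier character with ramification break $iq+1$. By Proposition \ref{prop:conductor}, this class is not in the image of \eqref{eq:global}.
\end{Remark}

\section{Selmer modules of regulated extensions}\label{sec:selmer}
We keep the notation of Section \ref{sec:global}. We describe two further conditions on extensions, translate them into Galois cohomology, and deduce Theorem \ref{mthm:selmer}.

\subsection{The conditions above $\ell$ and above $\infty$}
For a finite place $\fp$, we put
\[
\rH^1_\reg(F_\fp,T):=\delta\left(M^b_\fp+\langle\tau M^b_\fp\rangle\right)\subset\rH^1_g(F_\fp,T).
\]
This module only depends on the local representation $T$, since $M^b_\fp=\hat L_\fp[\varpi^{-1}]$ does by Theorem \ref{thm:model}. It equals $\rH^1_g(F_\fp,T)$ if $\fp\nmid\ell$.

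We also put $N:=M'\cap L[\fj^{-1}]$ and $N_\fp:=M'_\fp\cap L_\fp[\fj^{-1}]$. If $M'\subset\fj^{-h}M$, then $N\subset\fj^{-h}L$, because the successive quotients $\fj^{-i-1}L/\fj^{-i}L$ are projective over $\cO_F$. So $N$ is finitely generated over $A\otimes\cO_F$, and likewise for $N_\fp$. As $(\id-\tau_M)M\subset M'$, the extensions which are both integral and regulated form the modules
\[
\Ext^{1,\reg}_{\cO_F}(\one,\uM)=N/(\id-\tau_M)L,\qquad\Ext^{1,\reg}_{\cO_\fp}(\one,\uM_\fp)=N_\fp/(\id-\tau_M)L_\fp.
\]

\begin{Lemma}\label{lem:regulated}
The regulator induces an isomorphism
\[
\frac{\Ext^1_{\cM_F}(\one,\uM)}{\Ext^{1,\reg}_{\cM_F}(\one,\uM)}\otimes_AA_\ell\stackrel{\sim}{\longrightarrow}\bigoplus_{\fp\mid\ell}\frac{\rH^1_g(F_\fp,T)}{\rH^1_\reg(F_\fp,T)}.
\]
For every $\fp$, the image of $\Ext^{1,\reg}_{\cO_\fp}(\one,\uM_\fp)$ spans $\rH^1_\intg(F_\fp,T)\cap\rH^1_\reg(F_\fp,T)$ over $A_\ell$.
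\end{Lemma}
\begin{proof}
By \ref{G1} and Theorem \ref{thm:bounded}, the map is $Z\otimes_AA_\ell\to\bigoplus_{\fp\mid\ell}Z\otimes_{A\otimes F}\cA^b(F_\fp)$ for $Z=M[\fj^{-1}]/M'$. Both sides are exact in $Z$ and commute with unions. Every element of $Z$ is killed by a power of $\fj$, so we are reduced to $Z=(A\otimes F)/\fj=F$. The map is then the isomorphism $F\otimes_AA_\ell\to\prod_{\fp\mid\ell}F_\fp$.

By flatness, $\hat N_\fp$ is the intersection of $\hat L_\fp[j^{-1}]$ with $M^b_\fp+\langle\tau M^b_\fp\rangle$. The latter module contains $(\id-\tau_M)M^b_\fp$, so $\rH^1_\intg\cap\rH^1_\reg=\delta(\hat N_\fp)$ by Theorem \ref{thm:bounded}. We conclude by Lemma \ref{lem:approximation}.
\end{proof}

Now let $v\mid\infty$ and write $F_v=k(\!(\varpi)\!)$. We consider the affinoid algebra $F_v\langle A\rangle:=(A\otimes k)(\!(\varpi)\!)$. It is a subring of $\cA^b(F_v)$. For any nonconstant $t\in A$, it equals $A\otimes_{\bF[t]}F_v\langle t\rangle$, where $F_v\langle t\rangle$ is the Tate algebra. As $|\theta|>1$, the ideal $\fj$ generates the unit ideal in it. We put
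\[
M^\an_v:=M\otimes_{A\otimes F}F_v\langle A\rangle,\qquad Y_v:=M^\an_v/(\id-\tau_M)M^\an_v.
\]
The image of an extension in $Y_v$ vanishes if and only if the extension splits over $F_v\langle A\rangle$.

\begin{Lemma}\label{lem:infinity}
For $v\mid\infty$, we have $(M^\an_v)^{\tau_M=1}\otimes_AA_\ell=\rH^0(F_v,T)$, and $\delta$ induces an isomorphism $Y_v\otimes_AA_\ell\to\rH^1_g(F_v,T)$.
\end{Lemma}
\begin{proof}
By Theorem \ref{thm:bounded}, the two targets are the kernel and cokernel of $\id-\tau_M$ on $M^b_v$. Let $t$ generate a power of $\ell$. A basis of $M$ over $F[t]$ gives $M^\an_v=k[t](\!(\varpi)\!)^s$ and $M^b_v=k[\![t]\!](\!(\varpi)\!)^s$. For $c$ large, $\tau_M$ is a contraction of
\[
\Lambda:=\varpi^ck[t][\![\varpi]\!]^s\qquad\text{and of}\qquad\Lambda^b:=\varpi^ck[\![t]\!][\![\varpi]\!]^s.
\]
So $\id-\tau_M$ is bijective on both. We conclude by flatness, since $M^b_v/\Lambda^b=(M^\an_v/\Lambda)\otimes_{\bF[t]}\bF[\![t]\!]$ and $A_\ell=A\otimes_{\bF[t]}\bF[\![t]\!]$.
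\end{proof}

\subsection{Units and classes}
\begin{Definition}
We let $\Ext^{1,\reg}_{\cO_F,\infty}(\one,\uM)$ and $\Cl(\uM)$ be the kernel and the cokernel of the natural map $\Ext^{1,\reg}_{\cO_F}(\one,\uM)\to\bigoplus_{v\mid\infty}Y_v$.
\end{Definition}

This follows \cite{gazda2}, where $\uM$ is rigid analytically trivial and the Galois cohomology of its Betti realization stands in place of the $Y_v$. The first half of the next proof is Taelman's compactness argument \cite{taelman}. The second half uses the Cartier operator in the manner of Anderson \cite{anderson3}.

\begin{Proposition}\label{prop:finite}
The $A$-modules $\Ext^{1,\reg}_{\cO_F,\infty}(\one,\uM)$ and $\Cl(\uM)$ are finitely generated. If the weights of $\uM$ are all negative, then $\Cl(\uM)$ is finite and
\[
\rk_A\Ext^{1,\reg}_{\cO_F,\infty}(\one,\uM)=[F:K]\dim_F(M'/M)-\sum_{v\mid\infty}\dim_{K_\ell}\rH^0(F_v,V).
\]
\end{Proposition}
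\begin{proof}
Let $M^\an:=\prod_{v\mid\infty}M^\an_v$, and let $X$ be the complex $[\id-\tau_M:M^\an/L\to M^\an/N]$. The Snake Lemma gives $\rH^1(X)=\Cl(\uM)$ and an exact sequence
\begin{equation}\label{eq:units}
0\longrightarrow L^{\tau_M=1}\longrightarrow(M^\an)^{\tau_M=1}\longrightarrow\rH^0(X)\longrightarrow\Ext^{1,\reg}_{\cO_F,\infty}(\one,\uM)\longrightarrow0.
\end{equation}
Fix a nonconstant $t\in A$ and a basis of $M$ over $F[t]$ contained in $L$. Then $M^\an=F_\infty\langle t\rangle^s$, and
\[
\cO_F[t]^s\subset L\subset N\subset a^{-1}(t-\theta)^{-h}\cO_F[t]^s
\]
for some nonzero $a\in\cO_F$ and some $h$. As $\cO_F$ is discrete in $F_\infty$, the module $N$ is discrete in $M^\an$. Let $\Lambda\subset M^\an$ be a ball for the Gauss norm, so small that $\Lambda\cap N=0$ and that $\id-\tau_M$ is bijective on $\Lambda$. Then $X$ is quasi-isomorphic to a complex of $\bF[t]$-modules
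\[
M^\an/(L+\Lambda)\longrightarrow M^\an/(N+\Lambda).
\]
Both terms are finitely generated, because $\cO_F$ is cocompact in $F_\infty$. This proves the first assertion. The kernel of the natural projection from the first term onto the second is $N/L$, and $(N/L)\otimes_AK=M'/M$. Hence
\begin{equation}\label{eq:euler}
\rk_A\rH^0(X)-\rk_A\Cl(\uM)=[F:K]\dim_F(M'/M).
\end{equation}

Now assume that the weights are negative. Then $L^{\tau_M=1}=0$ by Lemma \ref{lem:weights}. By \eqref{eq:units}, \eqref{eq:euler} and Lemma \ref{lem:infinity}, it remains to show that every $\bF[t]$-linear map $f:\Cl(\uM)\to\bF[t]$ is zero.

Let $\Omega:=\Omega^1_{\cO_F/\bF}$, and let $\operatorname{Res}:\Omega\otimes_{\cO_F}F_\infty\to\bF$ be the sum of the traces of the residues. By Serre duality, it identifies $\Omega\otimes_{\cO_F}F_\infty$ with the continuous dual of $F_\infty$, and the discrete subgroup $\Omega$ with the annihilator of $\cO_F$. The $q$-Cartier operator $\cC$ satisfies $\cC(b^q\eta)=b\,\cC(\eta)$ and $\operatorname{Res}\circ\,\cC=\operatorname{Res}$. We apply both maps coefficientwise to series in $t$.

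Seen as a map on $M^\an$, $f$ vanishes on $\cO_F[t]^s+\Lambda$. So $f(x)=\operatorname{Res}(\eta x)$ for a row vector $\eta\in\Omega[t]^s$. It also vanishes on $\Phi\,\cO_F[t]^s\subset N$. So the coefficients of the Tate series $\eta\Phi$ lie in $\Omega^s$, and $\eta\Phi$ is a polynomial. The relation $f\circ\tau_M=f$ then reads $\eta=\cC(\eta\Phi)$. We view this identity of polynomials among Laurent series in $t^{-1}$, where $\cC(y)\Phi_n=\cC(y\,\tau(\Phi_n))$. By induction, $\eta=\cC^n(\eta\Phi_n)$ for all $n$. As $\cC$ does not increase the degree in $t$, Lemma \ref{lem:weights} gives $\eta=0$.
\end{proof}

\subsection{Selmer spaces and the Tate--Shafarevich module}
We define subspaces $\cL_v\subset\rH^1(F_v,V)$ by
\[
\cL_\fp:=\rH^1_f(F_\fp,V)\cap\left(\rH^1_\reg(F_\fp,T)\otimes_AK\right),\qquad\cL_v:=0\quad(v\mid\infty).
\]
For $\fp\nmid\ell$, the space $\cL_\fp$ consists of the unramified classes.

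\begin{Definition}\label{def:selmer}
We let $\Sel(V)$ consist of the classes $c\in\rH^1(F,V)$ with $c_v\in\cL_v$ for all $v$. We let $\Sel(V/T)$ consist of the classes $c\in\rH^1(F,V/T)$ such that $c_v$ lies in the image of $\cL_v$ for all $v$. The \emph{Tate--Shafarevich module} of $\uM$ is
\[
\Sha(\uM):=\bigoplus_\ell\coker\left(\Sel(\rV_\ell\uM)\longrightarrow\Sel(\rV_\ell\uM/\rT_\ell\uM)\right).
\]
\end{Definition}

Together with Proposition \ref{prop:finite}, the next statement gives Theorem \ref{mthm:selmer}.

\begin{Theorem}\label{thm:selmer}
For every $\ell$, the regulator induces an isomorphism $\Ext^{1,\reg}_{\cO_F,\infty}(\one,\uM)\otimes_AK_\ell\to\Sel(\rV_\ell\uM)$. The module $\Sha(\uM)$ is a quotient of the torsion submodule of $\Cl(\uM)$. In particular, it is finite.
\end{Theorem}
\begin{proof}
Write $U:=\Ext^{1,\reg}_{\cO_F,\infty}(\one,\uM)$. It is the kernel of
\[
\Ext^1_{\cO_F}(\one,\uM)\longrightarrow\frac{\Ext^1_{\cM_F}(\one,\uM)}{\Ext^{1,\reg}_{\cM_F}(\one,\uM)}\oplus\bigoplus_{v\mid\infty}Y_v.
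\]
We tensor with $K_\ell$. By Theorem \ref{thm:global} and Lemmas \ref{lem:regulated} and \ref{lem:infinity}, the kernel becomes $\Sel(V)$.

For the second assertion, put $Y_\fp:=\Ext^{1,\reg}_{\cM_{F_\fp}}(\one,\uM_\fp)/\Ext^{1,\reg}_{\cO_\fp}(\one,\uM_\fp)$ and consider the localization map
\[
\lambda:\Ext^{1,\reg}_{\cM_F}(\one,\uM)\longrightarrow Y:=\bigoplus_vY_v,
\]
where $v$ runs over all places. Its kernel is $U$. The $\cO_F$-module $M'/N$ is torsion, so it is the direct sum of the modules $(M'/N)\otimes_{\cO_F}\cO_\fp$, each of which surjects onto $Y_\fp$. The map to $\bigoplus_\fp Y_\fp$ is therefore surjective, with kernel $\Ext^{1,\reg}_{\cO_F}(\one,\uM)$. It follows that $\coker\lambda=\Cl(\uM)$.

Put $W:=K_\ell/A_\ell$. Let $E$ be $F$ or one of its completions, and $M_E:=M\otimes_FE$. By \ref{G2} and the additive Hilbert~90, $\rH^1(E,V/T)$ is the cokernel of $\id-\tau_M$ on $M_E\otimes_AW$. The modules $M_E$, $M'_E$ and, at an infinite place, $M^\an_v$ have the same reductions modulo the powers of $\ell$. Hence
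\[
\rH^1(E,V/T)=\Ext^{1,\reg}_{\cM_E}(\one,\uM_E)\otimes_AW,\qquad\text{and}\qquad\rH^1(F_v,V/T)=Y_v\otimes_AW\quad(v\mid\infty).
\]
By Lemma \ref{lem:regulated} and Theorem \ref{thm:local}\ref{item:f}, the space $\cL_\fp$ is spanned by the image of $\Ext^{1,\reg}_{\cO_\fp}(\one,\uM_\fp)$. So the quotient of $\rH^1(F_\fp,V/T)$ by the image of $\cL_\fp$ is $Y_\fp\otimes_AW$. Therefore $\Sel(V/T)$ is the kernel of $\lambda\otimes_AW$.

By the first assertion, the image of $\Sel(V)$ in this kernel is that of $U\otimes_AW$. The $\ell$-part of $\Sha(\uM)$ is thus the kernel of $(\operatorname{im}\lambda)\otimes_AW\to Y\otimes_AW$. This is a quotient of $\operatorname{Tor}^A_1(\Cl(\uM),W)$, which is the $\ell$-primary torsion of $\Cl(\uM)$. We sum over $\ell$, and finiteness follows from Proposition \ref{prop:finite}.
\end{proof}

\end{document}
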